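\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{exam}{Example}
\newcommand{\K}{{\cal K}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\begin{center}
{\large\bf On complex interpolation of Hardy subspaces\\
of rearrangement invariant spaces\\ in several variables}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the spaces $[H^p,H^\infty]_\theta$ on the ball and the polydisc of
$\mathbb C^n$. By a theorem of P.~Jones, for $n=1$ such a space equals $H^q$,
$1/q=(1-\theta)/p$. We prove that this is false for every $n\ge2$. For the ball
we find the exact substitute: $[H^p,H^\infty]_\theta$ contains the Hardy subspace
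of a rearrangement invariant space $X$ if and only if $X$ is contained in the
Lorentz space $L_{q,r}$, $1/r=1/q+\theta/2$. We also show that for $n\ge 2$ the
couple $(H^p,H^\infty)$ is not $\K$-monotone.
\end{abstract}

\begin{center}
{\large\bf 1. Introduction}
\end{center}

Let $\Omega$ be the unit ball or the unit polydisc of $\mathbb C^n$. Let $S$ be the
unit sphere or the torus $\mathbb T^n$, respectively, with the invariant probability
measure $\sigma$. We identify the Hardy space $H^p=H^p(\Omega)$, $1\le p\le\infty$,
with a subspace of $L_p(S,\sigma)$.

We write $f^*$ for the nonincreasing rearrangement of $|f|$. A rearrangement
invariant space (r.i.s.) is a Banach space $X$ of measurable functions on $[0,1]$
in which $x^*\le y^*$ and $y\in X$ force $x\in X$ and $\|x\|\le\|y\|$. Every r.i.s.\
lies in $L_1$, and its Hardy subspace is
$$H(X)=\{f\in H^1:\ f^*\in X\}.$$
The example that matters here is the Lorentz space $L_{q,r}$, defined by
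$$\|f\|_{q,r}=\Bigl(\int_0^1\bigl(s^{1/q}f^*(s)\bigr)^r\,\frac{ds}s\Bigr)^{1/r}<\infty .$$

For a Banach couple $(X_0,X_1)$ put
$$\K(t,x;X_0,X_1)=\inf\{\|x_0\|_{X_0}+t\|x_1\|_{X_1}:\ x=x_0+x_1\}.$$
A couple of subspaces is a {\it $\K$-subcouple} if its $\K$-functional is equivalent
to that of the ambient couple. A couple is {\it $\K$-monotone} if the inequality
$\K(\cdot,y)\le\K(\cdot,x)$ implies that $y=Ux$ for some linear operator $U$ bounded
on both spaces.

The space $[X_0,X_1]_\theta$ of the complex method consists of the values $G(\theta)$
of functions $G$ that are analytic in the strip $0<\Re\zeta<1$ and take values in
$X_j$ on the line $\Re\zeta=j$, with the usual continuity and decay conditions.
It is contained in the space $[X_0,X_1]^\theta$ of Calder\'on's second method
[2, Ch.~4].

A $\K$-subcouple inherits the real interpolation spaces of the ambient couple, but
it need not inherit the others. S.V.~Astashkin [1] proved that the Rademacher series
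form a $\K$-subcouple of $(L_\infty,G)$, where $G$ is the closure of $L_\infty$ in
$\exp L^2$. He then used the complex method to show that this subcouple is not a
partial retract. We ask what happens beyond the real method for the best known
$\K$-subcouple, that of Hardy spaces. Throughout the paper
$$1\le p<\infty,\qquad 0<\theta<1,\qquad \frac1q=\frac{1-\theta}p,\qquad
\frac1r=\frac1q+\frac\theta2 ,\eqno(1)$$
so that $1<r<q$. In one variable the answer is due to P.~Jones [3], [4]
(see also [5], [6]).

\medskip\noindent{\bf Theorem A.} {\it Let $n=1$. Then $(H^p,H^\infty)$ is a
$\K$-monotone $\K$-subcouple of $(L_p,L_\infty)$, and $[H^p,H^\infty]_\theta=H^q$.}
\medskip

The extension of Jones's theorems to the ball and the polydisc was recorded as an
open problem by G.~Pisier [5]. For the real method there are positive results.
J.~Bourgain [7] found a Calder\'on--Zygmund argument which applies to the
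Cauchy--Szeg\H o projection of the ball. S.V.~Kislyakov and Q.~Xu [8] proved that the
Hardy couple of the bidisc is a $\K$-subcouple (see [9] for a generalization).
Since $(X_0,X_1)_{\theta,1}\subset[X_0,X_1]_\theta$, in these cases
$$H(L_{q,1})\subset[H^p,H^\infty]_\theta\subset H^q .$$
We know of no published result that decides, for some $n\ge2$, whether the second
inclusion is an equality. On the infinite-dimensional torus interpolation fails
even for finite exponents; see [10]. Our first theorem shows that the complex method
fails as soon as there are two variables.

\begin{theor}
Let $n\ge2$, and let $\Omega$ be the ball or the polydisc. If $X$ is an r.i.s.\ and
$H(X)\subset[H^p,H^\infty]^\theta$, then $X\subset L_{q,r}$. Neither
$[H^p,H^\infty]_\theta$ nor $[H^p,H^\infty]^\theta$ has the form $H(X)$. In
particular, both spaces differ from $H^q$.
\end{theor}

The main result is that on the ball this is the only obstruction. The criterion has
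the same form as the Rodin--Semenov theorem on Rademacher series [11].

\begin{theor}
Let $n\ge2$, let $\Omega$ be the ball, and let $X$ be an r.i.s. Then
$$H(X)\subset[H^p,H^\infty]_\theta\qquad\mbox{if and only if}\qquad X\subset L_{q,r}.$$
Moreover, with a constant $C=C(n,p,\theta)$,
$$\|f\|_{[H^p,H^\infty]_\theta}\le C\|f\|_{q,r}\qquad\mbox{for}\quad f\in H(L_{q,r}).\eqno(2)$$
\end{theor}

The remaining part of Theorem A does not survive either.

\begin{theor}
For $n\ge2$ the couple $(H^p,H^\infty)$ on the ball or on the polydisc is not
$\K$-monotone.
\end{theor}

The closest earlier work is that of E.~Curc\u a [12], who answered a question of Jones
by disproving complex interpolation between the Sobolev spaces $W^{l,p}$ and
$W^{l,\infty}$. The idea of detecting the failure through a trace comes from there.
In the proof of Theorem 1 the trace is the restriction to a complex line.

To prove Theorem 2 we build the interpolating function one frequency scale at a time.
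Constructions of this kind, with quadratic errors, go back to A.~Uchiyama [13]. The
recursion is modelled on the Rudin--Shapiro recursion in the form given by
J.~Fournier [14], which is nearly unitary. In our setting this is true only on the
line $\Re\zeta=1$. The new point is the choice of weights whose growth from one scale
to the next absorbs the defect in the rest of the strip.

\begin{center}
{\large\bf 2. Proofs}
\end{center}

The letters $C$ and $M$ denote constants depending only on $n$, $p$, $\theta$. Their
values may change from line to line.

We first introduce a lacunary system $(e_j)_{j\ge1}$. For the ball put $d=n-1$,
$\xi=(1,0,\dots,0)$, and
$$e_j(z)=z_1^{2^j},\qquad \tau(z)=(1-|z_1|^2)^{n-1}.$$
For the polydisc put $d=1$, $\xi=(1,1,0,\dots,0)$, and
$$e_j(z)=\Bigl(2^{-j}\sum_{m=0}^{2^j-1}z_1^mz_2^{2^j-1-m}\Bigr)^2,\qquad
\tau(z)=\frac{|\arg(z_1/z_2)|}{\pi}.$$
In both cases $\tau$ is uniformly distributed on $[0,1]$, and $e_j(w\xi)=w^{N_j}$ for
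$w\in\mathbb C$, where $2^j\le N_j\le2^{j+1}$ and $N_{j+1}\ge2N_j$. With
$t_j=2^{-jd}$ we have on $S$
$$|e_j|\le C\min\{1,(t_j/\tau)^2\}.\eqno(3)$$
For $f\in H^1$ let $c_j(f)$ be the coefficient of $w^{N_j}$ in the Taylor series of
$f(w\xi)$. Thus $c_j(e_i)$ is $1$ for $i=j$ and $0$ otherwise.

\begin{prop}
If $n\ge2$, then
$$\bigl\|(t_j^{1/p}c_j(f))\bigr\|_{l_p}\le C\|f\|_p,\qquad
\bigl\|(t_j^{1/q}c_j(f))\bigr\|_{l_r}\le C\|f\|_{[H^p,H^\infty]^\theta}.\eqno(4)$$
\end{prop}

\begin{proof}
We use the restriction inequality
$$\int_{|w|<1}|f(w\xi)|^p(1-|w|)^{d-1}\,dA(w)\le C\|f\|_p^p,\eqno(5)$$
where $A$ is area measure. For the polydisc this is the theorem of Horowitz and
Oberlin [15] on the diagonal of the bidisc. For the ball, subharmonicity gives
$\int_S|f(z_1\xi)|^p\,d\sigma\le\|f\|_p^p$, and $z_1$ has density
$\frac{n-1}\pi(1-|w|^2)^{n-2}$.

The annuli $1-1/N_j\le|w|<1-1/(2N_j)$ are disjoint, and the weighted area of the
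$j$th one is equivalent to $t_j$. By Cauchy's formula, $|c_j(f)|^p$ is at most $C$
times the mean of $|f(w\xi)|^p$ over any circle in that annulus. So (5) gives the
first inequality in (4).

Parseval's identity gives $\|(c_j(f))\|_{l_2}\le\|f\|_\infty$. We now interpolate the
operator $f\mapsto(c_j(f))$. Since $l_2$ is reflexive, the two complex methods agree
on the target couple [2, Theorem 4.3.1]. By the Stein--Weiss theorem
[2, Theorem 5.5.3] and (1), they give the space $l_r$ with the weight $t_j^{1/q}$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $x=x^*\in X$. We must show that $x\in L_{q,r}$, and we may assume that $x\ge1$
and that $x$ is unbounded. Put $j_1=1$, and let $j_{i+1}$ be the least $j$ with
$x(t_j)\ge2x(t_{j_i})$. Let $J=\{j_1,j_2,\dots\}$.

Each interval $[2^{-(l+1)d}\tau,2^{-ld}\tau)$ contains at most one point $t_j$.
Hence (3) gives
$$\sum_{j\in J}x(t_j)|e_j|\le Cx(\tau)+C\sum_{l\ge0}2^{-2ld}\,x\bigl(2^{-(l+1)d}\tau\bigr).$$
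For a positive integer $a$, the function $x(\cdot/a)$ is equimeasurable with a sum of
$a$ disjoint copies of $x\chi_{[0,1/a]}$. So its norm is at most $a\|x\|_X$, and the
right-hand side, as a function of $\tau$, belongs to $X$. Therefore the series
$f=\sum_{j\in J}x(t_j)e_j$ converges in $H^1$, and $f\in H(X)$.

By the hypothesis and (4), $\sum_{j\in J}(t_j^{1/q}x(t_j))^r<\infty$. Since
$x(t_j)<2x(t_{j_i})$ for $j_i\le j<j_{i+1}$, the sum over all $j\ge1$ is also finite.
This means that $x\in L_{q,r}$.

For the second assertion, let $g$ be the outer function in the disc with
$$|g(e^{2\pi is})|=s^{-1/q}\log^{-1/r}(e/s),\qquad 0<s\le1.$$
It belongs to $L_q$ but not to $L_{q,r}$. Let $I$ be an inner function in $\Omega$
with $I(0)=0$. On the polydisc take $I=z_1$. On the ball such a function exists by
[16]. The map $I:S\to\mathbb T$ preserves measure, so composition with $I$ is an
isometry from each Hardy space of the disc into that of $\Omega$. By Theorem A,
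$$F=g\circ I\in[H^p,H^\infty]_\theta,\qquad F^*=g^*\notin L_{q,r}.\eqno(6)$$
If one of the two interpolation spaces were equal to $H(X)$, then (6) would
contradict the first assertion.
\end{proof}

Two auxiliary statements are needed for Theorem 2. Until the end of its proof,
$\Omega$ is the ball. The function $\rho(x,y)=|1-\langle x,y\rangle|^{1/2}$ satisfies
the triangle inequality on the closed ball. It is a metric on $S$, and a ball of
radius $t\le1$ in $S$ has measure equivalent to $t^{2n}$ [17, \S5.1]. Let ${\cal M}$ be
the corresponding Hardy--Littlewood maximal operator, and put
$$D_k=D_k(x,y)=1+2^k\rho(x,y),\qquad k\ge0.$$

Fix a smooth function $\varphi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
Let $E_k$ act on every circle $\{e^{is}x:s\in\mathbb R\}$ as the Fourier multiplier
$\varphi(4^{-k}|m|)$. Put $E_{-1}=0$ and $\Delta_k=E_k-E_{k-1}$. On holomorphic
polynomials, $E_k$ multiplies the homogeneous part of degree $m$ by $\varphi(4^{-k}m)$.

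Fix also a smooth function $\psi$ supported in $[1/8,4]$ and equal to $1$ on $[1/4,2]$.
Put $\kappa_0(w)=1+nw$ and
$$\kappa_k(w)=\sum_{m}\psi(4^{-k}m)\binom{m+n-1}{n-1}w^m\quad(k\ge1),\qquad
Q_kh(x)=\int_S\kappa_k(\langle x,y\rangle)h(y)\,d\sigma(y).$$
For every $h\in L_1$ the function $Q_kh$ is a holomorphic polynomial. For $k\ge1$ it
contains only degrees between $4^k/8$ and $4^{k+1}$. The expansion of the
Cauchy--Szeg\H o kernel shows that $Q_k\Delta_kf=\Delta_kf$ for every holomorphic
polynomial $f$.

\begin{prop}
Let $x\in S$, and suppose that $|h(y)|\le B\,D_k(x,y)^{L}$ for all $y\in S$. Then
$$|Q_kh(x)|\le C_LB,\qquad |Q_kh(y)-Q_kh(x)|\le C_LB\,2^k\rho(x,y)\quad
\mbox{if}\quad 2^k\rho(x,y)\le1 .$$
Moreover, for every $h\in L_1$,
$$\sup_{y\in S}D_k(x,y)^{-2n}|Q_kh(y)|\le C{\cal M}h(x).\eqno(7)$$
\end{prop}

\begin{proof}
For $k\ge1$, the differences of order $N$ of the coefficients of $\kappa_k$ are
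$O(4^{k(n-1-N)})$, and $O(4^k)$ of them are nonzero. Summation by parts gives, for
$|w|\le1$ and every $N$,
$$|\kappa_k(w)|+4^{-k}|\kappa_k'(w)|\le C_N4^{kn}(1+4^k|1-w|)^{-N}.\eqno(8)$$
For $k=0$ this is trivial. Since $\int_SD_k(x,z)^{-2n-1}d\sigma(z)\le C4^{-kn}$, the
first estimate follows.

Let $2^k\rho(x,y)\le1$ and $z\in S$. Decompose $z$ along $x$ and orthogonally to $x$.
The second component has length at most $\sqrt2\rho(x,z)$, and
$|x-y|\le\sqrt2\rho(x,y)$. Hence
$$|\langle x-y,z\rangle|\le\rho(x,y)^2+2\rho(x,y)\rho(x,z)\le
2^{1-k}\rho(x,y)D_k(x,z).$$
Each point $x'$ of the segment $[x,y]$ satisfies $\rho(x,x')\le2^{-k}$, so
$D_k(x',z)\ge D_k(x,z)/2$. By (8) and the mean value theorem, for every $N$,
$$|\kappa_k(\langle x,z\rangle)-\kappa_k(\langle y,z\rangle)|\le
C_N2^k\rho(x,y)\,4^{kn}D_k(x,z)^{-N}.$$
Integration gives the second estimate.

Finally, the ball with centre $y$ and radius $2^{j-k}$, $j\ge0$, lies in the ball with
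centre $x$ and radius $2^{j-k}D_k(x,y)$. So (8) gives
$|Q_kh(y)|\le C\sum_{j\ge0}2^{-j}D_k(x,y)^{2n}{\cal M}h(x)$, which is (7).
\end{proof}

\begin{prop}
Let $f$ be a holomorphic polynomial with $\|f\|_{q,r}=1$, and let $0<\eta<1$. There
are continuous functions $0<\lambda_{-1}\le\lambda_0\le\lambda_1\le\dots$ and
$\delta_k,\eps_k\ge0$ $(k\ge0)$ on $S$ with the following properties. Here
$v_k=\log^{1/2}(\lambda_k/\lambda_{k-1})$, and $C$, $M$ do not depend on $\eta$.

\smallskip
\noindent{\rm(a)} For all $x,y\in S$,
$$|\Delta_kf(y)|\le D_k^M\delta_k(x),\qquad \lambda_k(y)\le CD_k^M\lambda_k(x),\qquad
\eps_k(y)\le CD_k^M\eps_k(x).$$
{\rm(b)} $\delta_k\lambda_k^{\theta-1}\le\eps_k$, \ $\eps_l\le2^{(k-l)/2}\eps_k$ for
$l\le k$, \ and \ $\sum_k\eps_k^2\le C\eta^2$.

\smallskip
\noindent{\rm(c)} $|\log(\lambda_k(y)/\lambda_k(x))|\le CD_k^Mv_k(x)$ for all $x,y\in S$.

\smallskip
\noindent{\rm(d)} $|E_kf|\lambda_k^{\theta-1}\le C\eta$ \ and \
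$\sum_{k\ge0}|E_{k-1}f|^2(\lambda_{k-1}^{2\theta-2}-\lambda_k^{2\theta-2})\le C\eta^2$.

\smallskip
\noindent{\rm(e)} $\bigl\|(\sum_k\delta_k^2\lambda_k^{2\theta})^{1/2}\bigr\|_p^p\le
C\eta^{-q\theta}$.
\end{prop}

\begin{proof}
Put $\omega_{-1}=1$ and
$$\delta_k(x)=\sum_{l=0}^k2^{(l-k)/2}\sup_{y\in S}\frac{|\Delta_lf(y)|}{D_l(x,y)^{2n}},
\qquad
\omega_k=\Bigl(1+\max_{l\le k}|E_lf|^2+\sum_{l=0}^k\delta_l^2\Bigr)^{1/2}.$$
Let $\omega=\sup_k\omega_k$. By (7),
$$\omega\le1+\sup_l|E_lf|+C\Bigl(\sum_l({\cal M}\Delta_lf)^2\Bigr)^{1/2}.$$
The last two terms are sublinear operators in $f$, bounded on $L_t(S)$ for
$1<t<\infty$. This follows from the maximal and Littlewood--Paley inequalities on
circles, together with the Fefferman--Stein vector-valued inequality for ${\cal M}$
[18]. The Marcinkiewicz theorem yields $\|\omega\|_{q,r}\le C$. Thus the numbers
$\mu_j=2^j\sigma\{\omega\ge2^j\}^{1/q}$ satisfy $\mu_0=1$ and
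$\sum_{j\ge0}\mu_j^r\le C$.

For $t\ge1$ define
$$\beta(t)=\eta\Bigl(\sum_{j\ge0}\mu_j^r\min\{2^{-j}t,\,2^j/t\}\Bigr)^{1/2},\qquad
\Phi(t)=\frac t{\beta(t)} .$$
The function $\Phi$ is locally Lipschitz, and
$$\beta\le C\eta,\qquad \int_1^\infty\beta(t)^2\frac{dt}t\le C\eta^2,\qquad
\frac12\le\frac{t\Phi'(t)}{\Phi(t)}\le\frac32\quad\mbox{a.e.}\eqno(9)$$
We set
$$\lambda_k=\Phi(\omega_k)^{1/(1-\theta)},\qquad
\eps_k=\sum_{l=0}^k2^{(l-k)/2}\frac{\delta_l}{\Phi(\omega_l)} .$$

Write $\rho=\rho(x,y)$. Since $D_l(x,z)\le D_l(x,y)D_l(y,z)$, we have
$\delta_l(y)\le D_l^{2n}\delta_l(x)$, and the same holds with $x$ and $y$ interchanged.
Apply Proposition 2 to $\Delta_lf=Q_l\Delta_lf$ when $2^l\rho\le1$, and estimate the
two values of $\Delta_lf$ separately otherwise. We obtain
$$|\delta_l(y)-\delta_l(x)|+|\Delta_lf(y)-\Delta_lf(x)|\le C2^l\rho\,D_l^{2n}\delta_l(x).$$
We sum over $l\le k$ and use $\delta_l\le2^{(k-l)/2}\delta_k$. By the triangle
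inequality,
$$|\omega_k(y)-\omega_k(x)|\le CD_k^{2n+1}\delta_k(x).\eqno(10)$$
As $\delta_k\le\omega_k$, this gives $\omega_k(y)\le CD_k^{2n+1}\omega_k(x)$. Together
with (9), these estimates prove (a).

Next, $\delta_k^2\le\omega_k^2-\omega_{k-1}^2$, and $\Phi$ increases. Therefore
$$\sum_k\frac{\delta_k^2}{\Phi(\omega_k)^2}\le\int_1^\infty\frac{2t\,dt}{\Phi(t)^2}
\le C\eta^2,$$
and (b) follows from Young's convolution inequality. The same bound for $\delta_k^2$
and (9) give
$$v_k^2\ge\frac12\log\frac{\omega_k}{\omega_{k-1}}\ge\frac{\delta_k^2}{4\omega_k^2}.$$
On the other hand, by (9) and (10),
$$\Bigl|\log\frac{\lambda_k(y)}{\lambda_k(x)}\Bigr|\le
C\,\frac{|\omega_k(y)-\omega_k(x)|}{\min\{\omega_k(x),\omega_k(y)\}}\le
CD_k^M\frac{\delta_k(x)}{\omega_k(x)} .$$
This proves (c).

Since $|E_kf|\le\omega_k$, the first quantity in (d) is at most $\beta(\omega_k)$. The
second is at most
$$\int_1^\infty t^2\,\frac{2\Phi'(t)}{\Phi(t)^3}\,dt\le
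3\int_1^\infty\beta(t)^2\frac{dt}t .$$
So (d) follows from (9).

Finally, $\beta(t)^2\ge\eta^2\mu_j^r/2$ for $2^j\le t<2^{j+1}$, and
$q-qr\theta/2=r$ by (1). Hence the left-hand side of (e) does not exceed
$$\int_S\bigl(\omega\,\Phi(\omega)^{\theta/(1-\theta)}\bigr)^p\,d\sigma=
\int_S\omega^q\beta(\omega)^{-q\theta}\,d\sigma\le
C\eta^{-q\theta}\sum_j\mu_j^r\le C\eta^{-q\theta}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem 2]
The necessity is contained in Theorem 1, so it remains to prove (2). Holomorphic
polynomials are dense in $H(L_{q,r})$, as one sees by taking Fej\'er means along
circles. Thus we may assume that $f$ is a polynomial and $\|f\|_{q,r}=1$. We use
Proposition 3 with a small $\eta=\eta(n,p,\theta)$, to be chosen below. In particular,
we assume that $\eps_k\le1$.

\smallskip
{\it Step 1. The recursion.} We define entire functions $a_k(\zeta)$ and $b_k(\zeta)$
with values in $C(S)$. Put $a_{-1}=1$, $b_{-1}=0$, and for $k\ge0$
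$$h_k=\frac{\Delta_kf}{a_{k-1}(\theta)},\qquad
\gamma_k(\zeta)=Q_k\bigl(\lambda_k^{\theta-\zeta}h_k\bigr),\qquad
\gamma_k^\sharp(\zeta)=\overline{\gamma_k(2-\bar\zeta)},$$
$$u_k(\zeta)=Q_k\bigl(a_{k-1}(\zeta)\lambda_k^{\theta-\zeta}h_k\bigr),\qquad
b_k=b_{k-1}+u_k,\qquad a_k=a_{k-1}-\gamma_k^\sharp b_{k-1}.\eqno(11)$$
The values of $b_k$ are holomorphic polynomials. Also
$u_k(\theta)=Q_k\Delta_kf=\Delta_kf$, so
$$b_k(\theta)=E_kf.\eqno(12)$$
We prove by induction that everywhere on $S$, for $0\le s=\Re\zeta\le1$,
$$W_k(\zeta):=|a_k(\zeta)|^2+\lambda_k^{2s-2}|b_k(\zeta)|^2\le4,\qquad
|a_k(\theta)|\ge\frac12 .\eqno(13)$$
The second inequality also shows that the recursion is well defined.

For $k=-1$ the claim is clear. Suppose that (13) holds for all indices less than $k$.
Fix $\zeta$ in the strip and $x\in S$. We omit the argument $\zeta$. The quantities
$\delta_l$, $\eps_l$, $v_l$ are taken at $x$, and we write
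$\Lambda_l=\lambda_l(x)^{1-s}$ and $\rho=\rho(x,y)$.

\smallskip
{\it Step 2. The oscillation of $a_{k-1}$.} Let $l\le k$. Then
$|h_l|\le2|\Delta_lf|$ and $|a_{l-1}|\le2$. By (a), (b) and Proposition 2,
$$|u_l(x)|+|\gamma_l(x)|\le C\delta_l\lambda_l(x)^{\theta-s}\le C\eps_l\Lambda_l,\qquad
|\gamma_l^\sharp(x)|\le C\eps_l\Lambda_l^{-1}.\eqno(14)$$
If $2^l\rho\le1$, then in the same way
$$|u_l(y)-u_l(x)|\le C2^l\rho\,\eps_l\Lambda_l,\qquad
|\gamma_l^\sharp(y)-\gamma_l^\sharp(x)|\le C2^l\rho\,\eps_l\Lambda_l^{-1}.$$
For such $y$, summing the first bound over the indices less than $l$ gives
$|b_{l-1}(y)-b_{l-1}(x)|\le C2^l\rho\,\Lambda_l$. By (13) and (a) we also have
$|b_{l-1}(y)|\le C\Lambda_l$. Consequently
$$\bigl|(\gamma_l^\sharp b_{l-1})(y)-(\gamma_l^\sharp b_{l-1})(x)\bigr|\le
C2^l\rho\,D_l^M\eps_l .$$
This inequality also holds when $2^l\rho>1$. Indeed, (13) and (14) give
$|\gamma_l^\sharp b_{l-1}|\le C\eps_l$ at every point of $S$, and we can apply (a).
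Summing over $l<k$ and using (b), we get
$$|a_{k-1}(y)-a_{k-1}(x)|\le CD_k^M\eps_k\qquad\mbox{for all}\quad y\in S.$$
Proposition 2 now yields
$$u_k(x)-a_{k-1}(x)\gamma_k(x)=
Q_k\bigl[(a_{k-1}-a_{k-1}(x))\lambda_k^{\theta-\zeta}h_k\bigr](x)
=O(\eps_k^2\Lambda_k).\eqno(15)$$

\smallskip
{\it Step 3. The change of $W_k$.} Put
$$a=a_{k-1}(x),\qquad B=\frac{b_{k-1}(x)}{\Lambda_k},\qquad
\alpha=\frac{\gamma_k(x)}{\Lambda_k},\qquad \alpha'=\gamma_k^\sharp(x)\Lambda_k .$$
Then $|a|,|B|\le2$ and $|\alpha|,|\alpha'|\le C\eps_k$. By (11) and (15),
$$a_k(x)=a-\alpha'B,\qquad \frac{b_k(x)}{\Lambda_k}=B+\alpha a+O(\eps_k^2).$$
Expanding the squares, we obtain at the point $x$
$$W_k-W_{k-1}=-R_k+2\Re\bigl[(\alpha-\overline{\alpha'})\,a\overline B\,\bigr]
+O(\eps_k^2),\eqno(16)$$
where
$$R_k=|b_{k-1}(x)|^2(\Lambda_{k-1}^{-2}-\Lambda_k^{-2})
=|B|^2\bigl(e^{2(1-s)v_k^2}-1\bigr)\ge2(1-s)v_k^2|B|^2 .$$

Let $P(y)=\lambda_k(y)/\lambda_k(x)$. The definition of $\gamma_k^\sharp$ gives
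$$\alpha-\overline{\alpha'}=
Q_k\bigl[\lambda_k^{\theta-1-i\Im\zeta}\,h_k\,(P^{1-s}-P^{s-1})\bigr](x).$$
By (a) and (c),
$$|P^{1-s}-P^{s-1}|\le2(1-s)|\log P|\max\{P,P^{-1}\}\le C(1-s)D_k^Mv_k .$$
So $|\alpha-\overline{\alpha'}|\le C(1-s)\eps_kv_k$, by Proposition 2. The modulus of
the middle term in (16) is therefore at most
$$C(1-s)\eps_kv_k|B|\le2(1-s)v_k^2|B|^2+C\eps_k^2\le R_k+C\eps_k^2 .$$
We conclude that
$$-2R_k-C\eps_k^2\le W_k-W_{k-1}\le C\eps_k^2 .\eqno(17)$$
The constant here does not depend on $k$, $x$, $\zeta$ or $\eta$, and (17) holds for
all smaller indices as well.

Since $W_{-1}=1$, summation of (17) and (b) give $W_k\le1+C\eta^2$. At $\zeta=\theta$,
relations (12) and (d) show that
$$\sum_{l\le k}R_l\le C\eta^2,\qquad
\lambda_k^{2\theta-2}|b_k(\theta)|^2\le C\eta^2 .$$
Hence the lower bound in (17) gives $|a_k(\theta)|^2\ge1-C\eta^2$. We choose $\eta$ so
small that these two estimates imply (13). This completes the induction.

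\smallskip
{\it Step 4. The interpolating function.} Take $k$ so large that $E_kf=f$, and put
$G=b_k$. This is an entire function with values in a finite-dimensional space of
holomorphic polynomials. By (13) it is bounded in the strip, and
$\|G(\zeta)\|_\infty\le2$ for $\Re\zeta=1$. By (12), $G(\theta)=f$.

Let $\Re\zeta=0$. On each circle $\{e^{is}x\}$ the function $u_l$, $l\ge1$, has
spectrum in $[4^l/8,4^{l+1}]$, and $u_0$ has spectrum in $\{0,1\}$. For such analytic
polynomials the Littlewood--Paley inequality
$$\Bigl\|\sum_lu_l\Bigr\|_p\le C\Bigl\|\Bigl(\sum_l|u_l|^2\Bigr)^{1/2}\Bigr\|_p$$
holds on the circle for all $1\le p<\infty$ [19, Ch.~3]. Integrating its $p$th power
over $x$, we obtain the same inequality on $S$. By (14),
$|u_l|\le C\delta_l\lambda_l^\theta$, so (e) gives $\|G(\zeta)\|_p\le C$.

Thus the function $e^{(\zeta-\theta)^2}G(\zeta)$ shows that
$\|f\|_{[H^p,H^\infty]_\theta}\le C$.
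\end{proof}

\begin{proof}[Proof of Theorem 3]
Put $y_j=t_j^{-1/q}j^{-1/r}$ and $f=\sum_{j\ge1}y_je_j$. By (3),
$\|e_j\|_\infty\le C$ and $\|e_j\|_p\le Ct_j^{1/p}$. Since $p<q$, the series converges
in $H^p$. Splitting it at the index $N$, we get
$$\K(t,f;H^p,H^\infty)\le Cy_N(t_N^{1/p}+t).$$
For $t^p\le t_1$, choose $N$ with $t_{N+1}<t^p\le t_N$. Then, for the function $F$
in (6),
$$\K(t,f;H^p,H^\infty)\le Ct^{1-p/q}\log^{-1/r}(e/t^p)\le Ct\,F^*(t^p)
\le C\K(t,F;H^p,H^\infty).$$
The last step uses the bound $F^*(t^p)\le t^{-1}\|F_0\|_p+\|F_1\|_\infty$, valid
whenever $F=F_0+F_1$. For $t^p>t_1$ both $\K$-functionals lie between positive
constants. So $\K(\cdot,f)\le\K(\cdot,CF)$.

If the couple were $\K$-monotone, then $f=UF$ for some operator $U$ bounded on $H^p$
and on $H^\infty$. By (6) we would have $f\in[H^p,H^\infty]_\theta$. This contradicts
(4), because the sequence $t_j^{1/q}c_j(f)=j^{-1/r}$ is not in $l_r$.
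\end{proof}

\begin{center}
{\large\bf 3. Final remarks and examples}
\end{center}

Throughout this section $n\ge2$.

\begin{exam}
Theorem 2 allows us to find the coefficient space of the system $(e_j)$. Estimate (3)
and Young's convolution inequality give, on both domains,
$$\Bigl\|\sum_jy_je_j\Bigr\|_{q,u}\le C\bigl\|(t_j^{1/q}y_j)\bigr\|_{l_u},\qquad
u=q\ \mbox{ or }\ u=r.\eqno(18)$$
Combine this with (2) and (4), using the first inequality in (4) also with $q$ in
place of $p$. On the ball we obtain the two-sided estimates
$$\Bigl\|\sum_jy_j2^{j(n-1)/q}z_1^{2^j}\Bigr\|_{H^q}\asymp\|y\|_{l_q},\qquad
\Bigl\|\sum_jy_j2^{j(n-1)/q}z_1^{2^j}\Bigr\|_{[H^p,H^\infty]_\theta}\asymp\|y\|_{l_r}.$$
\end{exam}

\begin{exam}
On the ball, as $f$ runs over the nonzero holomorphic polynomials of degree at most
$N\ge2$,
$$\sup_f\frac{\|f\|_{[H^p,H^\infty]_\theta}}{\|f\|_q}\asymp(\log N)^{\theta/2}.$$
The lower bound follows from Example 1 with $y_j=1$ for $2^j\le N$. For the upper
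bound, note that $\|f\|_\infty\le CN^n\|f\|_q$. We split the integral defining
$\|f\|_{q,r}$ at $s=N^{-nq}$ and apply H\"older's inequality. This gives
$\|f\|_{q,r}\le C(\log N)^{1/r-1/q}\|f\|_q$, and it remains to use (2).
\end{exam}

\begin{rem}
The Riesz--Thorin theorem fails for operators defined on Hardy spaces of several
variables. Take $p=1$ and $\theta=1/2$, so that $q=2$ and $r=4/3$. Let $\nu$ be the
measure on the positive integers with $\nu(\{j\})=t_j^2$, and put
$Uf=(c_j(f)/t_j)_{j\ge1}$. The proof of Proposition 1 shows that $U$ is bounded from
$H^1$ to $L_1(\nu)$ and from $H^\infty$ to $L_2(\nu)$. The function $f$ from the proof
of Theorem 3 lies in $H^2$ by (18), but $Uf\notin L_{4/3}(\nu)$.

On the ball, Theorem 2 gives the correct conclusion: every operator with these two
endpoint bounds maps $H(L_{2,4/3})$ into $L_{4/3}(\nu)$.
\end{rem}

\begin{rem}
A partial retract of a $\K$-monotone couple is $\K$-monotone, and $(L_p,L_\infty)$ is
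$\K$-monotone. So, by Theorem 3, the Hardy couple is not a partial retract of
$(L_p,L_\infty)$, although for $n=1$ it is one [6]. In view of [8], the Hardy couple
of the bidisc is thus a $\K$-subcouple which is not a partial retract, like the
Rademacher couple in [1, Remark 3].
\end{rem}

\begin{rem}
On the polydisc we have proved only that the condition $X\subset L_{q,r}$ is
necessary. The proof of Theorem 2 relies on a one-parameter family of scales, and we
do not know whether (2) holds on the bidisc. On the ball, Theorem 2 determines the
largest space $H(X)$ contained in $[H^p,H^\infty]_\theta$. By (6) this inclusion is
strict, and we have no intrinsic description of the whole space.
\end{rem}

\begin{center}
{\large\bf References}
\end{center}

{\small
\begin{enumerate}
\item S.V.~Astashkin, About interpolation of subspaces of rearrangement invariant
spaces generated by Rademacher system, arXiv:math/0007117.
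\item J.~Bergh and J.~L\"ofstr\"om, {\it Interpolation Spaces. An Introduction},
Springer, 1976.
\item P.W.~Jones, $L^\infty$ estimates for the $\bar\partial$ problem in a half-plane,
{\it Acta Math.} 150 (1983), 137--152.
\item P.W.~Jones, On interpolation between $H^1$ and $H^\infty$, {\it Lecture Notes in
Math.} 1070, Springer, 1984, 143--151.
\item G.~Pisier, Interpolation between $H^p$ spaces and non-commutative
generalizations.~I, {\it Pacific J. Math.} 155 (1992), 341--368.
\item Q.~Xu, Notes on interpolation of Hardy spaces, {\it Ann. Inst. Fourier} 42
(1992), 875--889.
\item J.~Bourgain, Some consequences of Pisier's approach to interpolation,
{\it Israel J. Math.} 77 (1992), 165--185.
\item S.V.~Kislyakov and Q.~Xu, Real interpolation and singular integrals,
{\it St.~Petersburg Math. J.} 8 (1997), 593--615.
\item S.V.~Kislyakov and I.K.~Zlotnikov, Interpolation for intersections of
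Hardy-type spaces, arXiv:1903.09959.
\item V.~Andersson, Exotic operators on the Hardy spaces of the infinite-dimensional
torus, arXiv:2609.12859.
\item V.A.~Rodin and E.M.~Semenov, Rademacher series in symmetric spaces,
{\it Anal. Math.} 1 (1975), 207--222.
\item E.~Curc\u a, On the interpolation of the spaces $W^{l,1}(\mathbb R^d)$ and
$W^{r,\infty}(\mathbb R^d)$, {\it Rev. Mat. Iberoam.} 39 (2023).
\item A.~Uchiyama, A constructive proof of the Fefferman--Stein decomposition of
${\rm BMO}(\mathbb R^n)$, {\it Acta Math.} 148 (1982), 215--241.
\item J.J.F.~Fournier, An interpolation problem for coefficients of $H^\infty$
functions, {\it Proc. Amer. Math. Soc.} 42 (1974), 402--408.
\item C.~Horowitz and D.M.~Oberlin, Restrictions of $H^p$ functions to the diagonal
of $U^n$, {\it Indiana Univ. Math. J.} 24 (1975), 767--772.
\item A.B.~Aleksandrov, The existence of inner functions in the ball,
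{\it Mat. Sb.} 118 (1982), 147--163.
\item W.~Rudin, {\it Function Theory in the Unit Ball of $\mathbb C^n$}, Springer, 1980.
\item L.~Grafakos, L.~Liu and D.~Yang, Vector-valued singular integrals and maximal
functions on spaces of homogeneous type, {\it Math. Scand.} 104 (2009), 296--310.
\item H.-J.~Schmeisser and H.~Triebel, {\it Topics in Fourier Analysis and Function
Spaces}, Wiley, 1987.
\end{enumerate}}

\end{document}
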